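\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}

\title{Liouville theorem for Monge--Amp\`ere obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every nonnegative entire convex solution of $\det D^2v=v^q$ in $\R^n$, $0<q<n$, with bounded zero set is radial after an affine change of variables. We also show that a local solution is asymptotic to an affine image of $|x|^{2n/(n-q)}$ at an isolated zero, and we determine its optimal regularity there. This answers a question of Jin, Tu and Xiong. The proofs treat the level sets of $v$ as a Gauss curvature flow of second order in time, for which we find a monotone entropy. The same entropy shows that, in every dimension, an entire translator of the flow by a sub-affine-critical power of the Gauss curvature has a unique asymptotic shrinker.
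\end{abstract}

\maketitle

\section{Introduction}

By the theorem of J\"orgens \cite{Jor54}, Calabi \cite{Cal58} and Pogorelov \cite{Pog72}, every entire convex solution of $\det D^2v=1$ is a quadratic polynomial. In other words, it becomes radial after an affine change of variables. Caffarelli--Li \cite{CL03} extended the theorem to right-hand sides which are constant outside a compact set.

\bigskip

This paper is concerned with the Monge--Amp\`ere obstacle problem
\begin{equation}\label{eq:MA}
\det D^2v=g\,v^q\chi_{\{v>0\}},\qquad v\ge0,
\end{equation}
in dimension $n\ge2$, where $g>0$, $0\le q<n$, and solutions are convex functions satisfying the equation in the sense of Aleksandrov. The case $q=0$ was introduced by Savin \cite{Sav05}. For $q>0$, \eqref{eq:MA} is the local form of the $L_p$ Minkowski problem \cite{Lut93,CW06} in $\R^{n+1}$ with $p=q+1$. There $v$ is the support function of a convex body in an affine chart, and $\{v=0\}$ represents the normal cone of the body at the origin.

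We recall what is known. For $q=0$, the regularity of the free boundary $\pa\{v=0\}$ was established by Savin \cite{Sav05} and Huang--Tang--Wang \cite{HTW24}, and the entire solutions with bounded zero set were classified, in dual form, by Jin--Xiong \cite{JX16}. Jin--Tu--Xiong \cite{JTX25} developed the free boundary theory for all $0\le q<n$ and classified the entire solutions with unbounded zero set.

Two problems remain when $q>0$. The first is to classify the entire solutions whose zero set is bounded or empty. The second is to find the optimal regularity at an isolated zero, which is stated in \cite{JTX25} to be open even for $n=2$ and $g\equiv1$. In both problems one has to control the shape of the sublevel sets over infinitely many scales, while the equation is invariant under the noncompact group $SL(n)$.

\bigskip

We solve both problems in all dimensions. For $0<q<n$ put
\[
\ka=\frac{2n}{n-q}>2,\qquad v_0(x)=\big(\ka^n(\ka-1)\big)^{-\frac1{n-q}}|x|^\ka ,
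\]
so that $\det D^2v_0=v_0^q$.

\begin{theorem}\label{thm:Liouville}
Let $0<q<n$, and let $v\ge0$ be a convex solution of $\det D^2v=v^q$ in $\R^n$ whose zero set is bounded, possibly empty. Then there are $T\in SL(n)$ and $a\in\R^n$ such that $v(a+Tx)$ is a radial function of $x$.
\end{theorem}

To state the local result, let $\ka_*=\ka$ if $\ka$ is not an even integer. If $\ka$ is an even integer, let $\ka_*\in(\ka+1,\ka+2)$ be the positive root of
\[
\frac{\sigma(\sigma-1)}{\ka-1}+(n-1)\sigma=n\ka+n+3 .
\]
For $\sigma>0$ we write $C^{[\sigma]}$ for the class $C^{k,\gamma}$ with $k+\gamma=\sigma$ and $\gamma\in(0,1]$.

\begin{theorem}\label{thm:zero}
Let $0<q<n$, and let $v$ solve \eqref{eq:MA} in a ball centered at the origin, with $\{v=0\}=\{0\}$ and $g$ positive and H\"older continuous.
\begin{enumerate}[\normalfont(i)]
\item There are $\delta>0$ and a linear map $T$ with $(\det T)^2=g(0)$ such that, in a punctured neighborhood of the origin,
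\begin{equation}\label{eq:asymp}
|D^j(v-v_0\circ T)(x)|\le C_j|x|^{\ka-j+\delta}\qquad\text{for } j=0,1,2.
\end{equation}
\item If $g$ is smooth, then \eqref{eq:asymp} holds for all $j$, and $v\in C^{[\ka_*]}$ near the origin.
\item The exponent $\ka_*$ cannot be increased, even for $g\equiv1$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item By Theorem \ref{thm:Liouville}, a nonempty bounded zero set is a point or a solid ellipsoid. Together with \cite{JTX25}, this completes the classification of entire solutions of \eqref{eq:MA} with $g\equiv 1$.
\item For $n=2$, $q=1$ the optimal exponent is $\ka_*=2\sqrt{10}-1$. The equation $\det D^2v=|x|^\beta$ in the plane, which has the same type of degeneracy, admits several different behaviors at the origin when $\beta>0$; see Daskalopoulos--Savin \cite{DS09}. For \eqref{eq:MA} there is only one.
\item For $1<p<n+1$, K.~Choi--Kim--Lee \cite[Theorem 1.2]{CKL} use the model $v_0$ to exhibit a solution of the $L_p$ Minkowski problem of class at most $C^{1,\frac{n-p+1}{n+p-1}}$. Theorem \ref{thm:zero} shows that this behavior is universal. Suppose that the density is positive and H\"older continuous, and that the origin is a boundary point with a unique normal. Near the origin the hypersurface is the graph of the Legendre transform $v^*$, and \eqref{eq:asymp} shows that $v^*(y)$ is comparable to $|y|^{1+\frac1{\ka-1}}$ and $|D^2v^*(y)|\le C|y|^{\frac1{\ka-1}-1}$. So the exact H\"older exponent of the normal there is $\frac1{\ka-1}=\frac{n-p+1}{n+p-1}$.
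\end{enumerate}
\end{remark}

\bigskip

Our proofs use a Gauss curvature flow, as does \cite{CKL}. There the degenerate $L_p$ equation is studied by regarding a solution as a soliton of a Gauss curvature flow and working with the flow instead. The flow of \cite{CKL} has the power $\frac1{1-p}$, so it is not available for $p>1$, and we do not use its curvature estimate. We find a flow inside the solution itself. Consider the more general equation
\begin{equation}\label{eq:gen}
\det D^2v=\Gamma\, v^q|Dv|^{-\beta},\qquad q,\beta\ge0,\quad N:=n+\beta>q,\quad \ka:=\frac{n+N}{N-q},
\end{equation}
where $\Gamma$ is a smooth positive function. For $\beta=0$ this is the exponent $\ka$ above. The level sets of $v$ move by a Gauss curvature flow of second order in time, and the following theorem gives an entropy for it.

\begin{theorem}\label{thm:flow}
Let $v$ be a convex function with compact sublevel sets and $v(0)=\min v=0$. Suppose that, away from the origin, $v$ is smooth, $D^2v>0$, and \eqref{eq:gen} holds. Let $H(\cdot,s)$ be the support function of $\Omega_s=e^{-s}\{v\le e^{\ka s}\}$, let $K(\cdot,s)$ be the Gauss curvature of $\pa\Omega_s$ as a function of the normal, and put $A=H+\pa_sH$. Then $A>0$, and
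\[
\cE_v(s)=\ka^{-N}|\Omega_s|+\int_{\bS^{n-1}}\Big(\frac{\ka-1}{N}H^{-N}+\Psi(H,A)\Big),
\]
where
\[
\Psi(H,A)=\frac{HA^{-N-1}}{N+1}-\frac{A^{-N}}N+\frac{H^{-N}}{N(N+1)}\ge0,
\]
satisfies
\begin{equation}\label{eq:mono}
\cE_v'=-\Big(\ka-\frac N{N+1}\Big)\int_{\bS^{n-1}}(A-H)(H^{-N-1}-A^{-N-1})+\ka^{-N}\int_{\bS^{n-1}}\frac{(1-\Gamma)\,\pa_sH}{K}.
\end{equation}
In particular, if $\Gamma\equiv1$, then $\cE_v$ is nonincreasing. If it is constant, then $H$ does not depend on $s$ and
\begin{equation}\label{eq:soliton}
H^{N+1}=(\ka-1)\ka^NK.
\end{equation}
\end{theorem}

Equation \eqref{eq:soliton} is the isotropic $L_p$ Minkowski problem in $\R^n$ with $p=-N$. It describes the shrinkers of the flow by $K^{1/(N+1)}$. For $\beta=0$ this is the affine normal flow, whose closed shrinkers are ellipsoids, and $\cE_v$ is affine invariant.

Formula \eqref{eq:mono} plays the role of Weiss' formula \cite{Wei99} for the classical obstacle problem. Without the term $\Psi$, the functional is a Lagrangian form of Andrews' entropy \cite{And96,And97}. A different monotonicity formula for Monge--Amp\`ere equations, in the setting of optimal transport, is due to Collins--Tong \cite{CT25}. In dimension two, B.~Choi--K.~Choi--Kim \cite{CCK} studied translators through the support functions of their level curves.

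The case $q=0$, $\beta>0$ of Theorem \ref{thm:flow} applies to translators in all dimensions. A convex graph translates vertically with unit speed under the flow by $K^\alpha$ if
\begin{equation}\label{eq:trans}
\det D^2v=(1+|Dv|^2)^{\frac{n+2}2-\frac1{2\alpha}}.
\end{equation}
Entire solutions were constructed by Urbas \cite{Urb98} and Jian--Wang \cite{JW14}. For $n=2$ and $\alpha<\frac14$ they were classified in \cite{CCK}, where a main step is to show that the level curves converge to a shrinker. We prove this step for every $n$.

\begin{theorem}\label{thm:trans}
Let $0<\alpha<\frac1{n+2}$ and $\ka=1+\frac{n\alpha}{1-2\alpha}$, and let $v$ be a smooth convex solution of \eqref{eq:trans} in $\R^n$. As $\lambda\to\infty$, the functions $\lambda^{-\ka}v(\lambda x)$ converge in $C^\infty_{\rm loc}(\R^n\setminus\{0\})$ to a positive homogeneous function. Its level sets are closed, smooth, strictly convex shrinkers of the flow by $K^{\frac\alpha{1-\alpha}}$ in $\R^n$.
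\end{theorem}

We do not classify the translators with a given limit. For recent results on the possible limits when $\alpha$ is close to $\frac1{n+2}$, see \cite{LL26,Raj26}.

\bigskip

Section \ref{sec:prelim} collects known results and comparison lemmas. Theorem \ref{thm:flow} is proved in Section \ref{sec:evolution}, and in Section \ref{sec:blowup} we use it to identify all blow-up and blow-down limits. Theorems \ref{thm:Liouville}, \ref{thm:zero} and \ref{thm:trans} are proved in Sections \ref{sec:Liouville}, \ref{sec:zero} and \ref{sec:trans}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Monge--Amp\`ere equation}
We write $\mu_v$ for the Monge--Amp\`ere measure of a convex function $v$. We use the comparison principle, the solvability of the Dirichlet problem in a ball, and the weak continuity of $\mu_v$ under locally uniform convergence. These facts and the next two theorems can be found in \cite{Fig17}.

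\begin{thmx}[Aleksandrov]\label{thm:A}
Let $S$ be a bounded convex domain, and let $v\in C(\overline S)$ be convex with $v=h$ on $\pa S$. Then, for $x\in S$,
\[
(h-v(x))^n\le C_n\min\big\{|S|,\ \operatorname{diam}(S)^{n-1}\operatorname{dist}(x,\pa S)\big\}\,\mu_v(S).
\]
\end{thmx}

\begin{thmx}[Caffarelli \cite{Caf90a,Caf90b,Caf91}]\label{thm:B}
Let $v$ be convex, and let $U$ be an open subset of its domain.
\begin{enumerate}[\normalfont(i)]
\item Suppose that $\det D^2v$ lies locally between two positive constants in $U$. If $\ell$ is a supporting affine function and $\{v=\ell\}$ has more than one point, then $\{v=\ell\}$ has no extreme point in $U$.
\item Suppose that $v$ is strictly convex in $U$, that $v_j\to v$ locally uniformly, and that $\det D^2v_j=F_j$ with $F_j$ and $1/F_j$ locally uniformly bounded in $U$. Then, on each compact subset of $U$ and for large $j$, the $v_j$ are bounded in $C^{1,\gamma_0}$ for some $\gamma_0>0$. They are bounded in $C^{2,\gamma}$ if the $F_j$ are locally bounded in $C^\gamma$, $0<\gamma<1$.
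\end{enumerate}
\end{thmx}

\begin{thmx}[Calabi \cite{Cal72}, Petty \cite{Pet85}]\label{thm:C}
Let $H>0$ be the support function of a smooth convex body in $\R^n$ with positive Gauss curvature $K$. If $H^{n+1}/K$ is constant, then the body is an ellipsoid centered at the origin.
\end{thmx}

\subsection{Comparison}
From here on, except in Sections \ref{sec:evolution} and \ref{sec:trans}, we assume $0<q<n$ and $\ka=\frac{2n}{n-q}$. If $v$ solves \eqref{eq:MA}, then $\lambda v$ solves it with $\lambda^{n-q}g$ in place of $g$, and
\begin{equation}\label{eq:scale}
\tilde v(x)=h^{-1}v(a+Tx),\qquad \det T=h^{n/\ka},
\end{equation}
solves it with $g(a+Tx)$ in place of $g$. We call $\tilde v$ a \emph{rescaling of $v$ at height $h$}. A nonnegative convex function $v$ is a \emph{subsolution} if $\det D^2v\ge v^q$, and a \emph{supersolution} if $\det D^2v\le v^q$.

\begin{lemma}\label{lem:comp}
Let $B=B_R(0)$, and let $v,w\in C(\overline B)$ be nonnegative and convex.
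\begin{enumerate}[\normalfont(i)]
\item If $v$ is a subsolution and $w$ is a supersolution, then $v-w\le\max_{\pa B}(v-w)_+$.
\item If $v\le1$ solves \eqref{eq:MA} with $|g-1|\le\omega\le\frac12$, and $\det D^2w=w^q$, then
\[
\|v-w\|_{L^\infty(B)}\le\|v-w\|_{L^\infty(\pa B)}+C\omega .
\]
\item If $v$ is a subsolution and $v<v_0$ on $\pa B$, then $v$ vanishes near the origin. If $v$ is a supersolution and $v>v_0$ on $\pa B$, then $v>0$ in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $M=\max_{\pa B}(v-w)_+$. On the open set $\{v>w+M\}$ we have $\det D^2v\ge\det D^2w$, so this set is empty by the comparison principle.

(ii) Put $\lambda_\pm=(1\mp\omega)^{-1/(n-q)}$. Then $\lambda_+v$ is a subsolution, $\lambda_-v$ is a supersolution, and $|\lambda_\pm v-v|\le C\omega$. Now apply (i).

(iii) The boundary inequality also holds with $v_0(\cdot-a)$ in place of $v_0$ for all small $a$. In the first case (i) gives $v(a)\le0$. In the second case it gives $v(x)\ge v_0(x-a)$, and we may choose $a\ne x$.
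\end{proof}

\begin{lemma}\label{lem:radial}
For any $R,b>0$ there is a radial solution of $\det D^2V=V^q$ in $\R^n$ with $V=b$ on $\pa B_R$.
\end{lemma}

\begin{proof}
Map $w\in C(\overline B_R)$ to the convex solution of $\det D^2V=\min\{w_+,b\}^q$ with boundary value $b$. By Theorem \ref{thm:A} and Schauder's theorem, this map has a fixed point $V$. We have $V\le b$, and $V\ge0$ because $\det D^2V=0$ on $\{V<0\}$. By Lemma \ref{lem:comp}, $V$ is unique and hence radial. Its profile satisfies
\[
V'(r)^n=n\int_0^r\rho^{n-1}V(\rho)^q\,d\rho .
\]
We continue $V$ by this equation. Since $V'\le rV^{q/n}$ and $q<n$, the solution exists for all $r$.
\end{proof}

\subsection{Notations}
We write $r=|x|$ and $S_h=\{v<h\}$. We denote by $\cF$ the set of all functions $V(T(x-a))$, where $V\not\equiv0$ is a nonnegative entire radial solution of $\det D^2V=V^q$, $T\in SL(n)$ and $a\in\R^n$. This set is invariant under \eqref{eq:scale}. The positive constants $c$ and $C$ may change from line to line.

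\section{Evolution equations}\label{sec:evolution}

In this section $v$, $N$ and $\ka$ are as in Theorem \ref{thm:flow}.

\begin{lemma}\label{lem:evol}
The normalized level sets satisfy $A>0$ and
\begin{equation}\label{eq:flow}
\pa_sH=A-H,\qquad (\ka-1)A^{-N-1}-A^{-N-2}\pa_sA=\frac{\ka^{-N}\Gamma}{K}.
\end{equation}
\end{lemma}

\begin{proof}
Let $u(\cdot,t)$ be the support function of $\{v\le t\}$, let $X(z,t)$ be the point of $\{v=t\}$ with outer normal $z$, and let $K_t$ be the Gauss curvature there. Write $Dv(X)=\rho z$. Differentiating $v(X)=t$ and $u=\langle X,z\rangle$ in $t$ gives $u_t=1/\rho$.

The map $(z,t)\mapsto X$ has Jacobian $u_t/K_t$, and the map $(z,t)\mapsto\rho z$ has Jacobian $\rho^{n-1}\rho_t$. Hence $\det D^2v=\rho^n\rho_tK_t$, and \eqref{eq:gen} becomes
\[
\rho^N\rho_t=\frac{\Gamma t^q}{K_t},\qquad\text{that is,}\qquad u_{tt}=-\frac{\Gamma t^q\,u_t^{N+2}}{K_t}.
\]
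Put $t=e^{\ka s}$. Then $u=e^sH$, $K_t=e^{-(n-1)s}K$ and $\rho=\ka e^{(\ka-1)s}/A$. In particular $A>0$, and
\[
\rho^N\rho_t=\ka^Ne^{(N\ka-N-1)s}\big((\ka-1)A^{-N-1}-A^{-N-2}\pa_sA\big).
\]
Since $N\ka-N-1=q\ka+n-1$, the exponential factors cancel and we obtain \eqref{eq:flow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
We have
\[
\pa_A\Psi=A^{-N-2}(A-H),\qquad \pa_H\Psi=\frac{A^{-N-1}-H^{-N-1}}{N+1},\qquad \Psi(H,H)=0.
\]
The first and last identities give $\Psi\ge0$. Using $\frac d{ds}|\Omega_s|=\int K^{-1}\pa_sH$ and $A-H=\pa_sH$, we get
\[
\cE_v'=\int_{\bS^{n-1}}\pa_sH\Big(\frac{\ka^{-N}}K-(\ka-1)H^{-N-1}+A^{-N-2}\pa_sA+\frac{A^{-N-1}-H^{-N-1}}{N+1}\Big).
\]
Substituting for $A^{-N-2}\pa_sA$ from \eqref{eq:flow} gives \eqref{eq:mono}. Note that $\ka>1$, and that the first integrand in \eqref{eq:mono} is positive unless $A=H$. So if $\Gamma\equiv1$ and $\cE_v$ is constant, then $A\equiv H$, and \eqref{eq:flow} reduces to \eqref{eq:soliton}.
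\end{proof}

\begin{lemma}\label{lem:inv}
If $\beta=0$ and $\tilde v$ is a rescaling \eqref{eq:scale} of $v$ with $a=0$, then $\cE_{\tilde v}(s)=\cE_v(s+\ka^{-1}\log h)$.
\end{lemma}

\begin{proof}
The normalized sublevel sets of $\tilde v$ are the images of $\Omega_{s+\ka^{-1}\log h}$ under a fixed element of $SL(n)$. Extend $H$ and $A$ to $\R^n\setminus\{0\}$ as homogeneous functions of degree one. Since $N=n$, the integrand in $\cE_v$ is homogeneous of degree $-n$. The integral of such a function over $\bS^{n-1}$ is invariant under $SL(n)$, and so is the volume.
\end{proof}

\section{Blow-up limits}\label{sec:blowup}

We start with estimates for the sublevel sets. Estimates of this type go back to Caffarelli \cite{Caf91}; see also \cite{Sav05,JTX25}.

\begin{lemma}\label{lem:sections}
Let $v$ solve \eqref{eq:MA} in a convex domain, with $\Lambda^{-1}\le g\le\Lambda$. The following hold with constants depending only on $n,q,\Lambda$.
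\begin{enumerate}[\normalfont(i)]
\item If $v\le h$ on an ellipsoid $E$ with $|E|\ge Ch^{n/\ka}$, then $|\{v=0\}|\ge2^{-n}|E|$.
\item Suppose that $h>0$, that $S_h$ is compactly contained in the domain, that $v(0)\le h/4$, and that $|\{v=0\}|\le h^{n/\ka}$. Then
\begin{equation}\label{eq:engulf}
\tfrac13S_h\subset S_{h/2}\subset(1-c)S_h,
\end{equation}
and there is a linear map $T_h$ with $\det T_h=h^{n/\ka}$ and $B_c\subset T_h^{-1}S_h\subset B_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) After a unimodular affine map, $E=B_{2R}$. If $C$ is large, then $v_0>\Lambda^{1/(n-q)}h$ on $\pa B_R$. We apply Lemma \ref{lem:comp}(iii) to the subsolution $\Lambda^{1/(n-q)}v$ in $B_R(a)$ for each $a\in B_R$. This gives $v=0$ in $B_R$.

(ii) Applying (i) to the John ellipsoid of $S_h$ gives $|S_h|\le Ch^{n/\ka}$. By Theorem \ref{thm:A}, $h^n\le Ch^q|S_h|^2$, so $|S_h|\ge ch^{n/\ka}$.

Choose $T_h$ with $\det T_h=h^{n/\ka}$ so that the John ellipsoid of $T_h^{-1}S_h$ is a ball. For $\tilde v=h^{-1}v\circ T_h$, the set $\{\tilde v<1\}$ has bounded diameter and bounded Monge--Amp\`ere measure. By Theorem \ref{thm:A}, the set $\{\tilde v<\frac12\}$, which contains the origin, has distance at least $c$ from $\pa\{\tilde v<1\}$. This gives the bounds on $T_h^{-1}S_h$ and the second inclusion in \eqref{eq:engulf}. The first inclusion follows from convexity.
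\end{proof}

If $v$ is as in Theorem \ref{thm:Liouville}, then every $S_h$ is bounded. Indeed, an unbounded open convex set contains ellipsoids of arbitrarily large volume, which is excluded by Lemma \ref{lem:sections}(i). After a translation or a dilation, it therefore suffices to consider the following two situations.
\begin{enumerate}[(I)]
\item $v$ is as in Theorem \ref{thm:Liouville}, $v(0)=\min v$, and $h\to\infty$.
\item $v$ is as in Theorem \ref{thm:zero}, $g(0)=1$, and $h\to0$.
\end{enumerate}
In both, Lemma \ref{lem:sections}(ii) applies to all heights close enough to the limit. In (II), iterating \eqref{eq:engulf} gives
\begin{equation}\label{eq:diam}
\operatorname{diam}S_h\le Ch^c .
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $w\ge0$ solve $\det D^2w=w^q$ in $\R^n$ with $\{w=0\}=\{0\}$. Then $w$ is smooth and $D^2w>0$ in $\R^n\setminus\{0\}$.
\end{lemma}

\begin{proof}
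Let $\ell$ be a supporting affine function. Suppose that $\{w=\ell\}$ contains a ray with direction $e$. Then $w-\ell\ge0$ is nonincreasing in the direction $e$, so it is bounded on $B_2+\R_+e$. Hence the subgradients of $w$ are bounded on $Z=B_1+\R_+e$, and $\mu_w(Z)<\infty$. This is impossible, since $w\ge c>0$ outside $B_1$.

So $\{w=\ell\}$ is compact. If it had more than one point, it would have an extreme point other than the origin, contrary to Theorem \ref{thm:B}(i). Thus $w$ is strictly convex, and the claim follows from Theorem \ref{thm:B}(ii) and Schauder theory.
\end{proof}

\begin{lemma}\label{lem:compact}
In situation {\rm(I)} or {\rm(II)}, every sequence of heights has a subsequence $h_j$ such that $v_j=h_j^{-1}v\circ T_{h_j}$ converges locally uniformly in $\R^n$, and in $C^2_{\rm loc}(\R^n\setminus\{0\})$, to a function $w$ as in Lemma \ref{lem:smooth}.
\end{lemma}

\begin{proof}
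We iterate \eqref{eq:engulf}. For each integer $i\ge0$ and all large $j$,
\[
(1-c)^{-i}B_c\subset\{v_j<2^i\},\qquad 3^{-i}B_c\subset\{v_j<2^{-i}\}\subset(1-c)^iB_C .
\]
So a subsequence converges locally uniformly to a convex function $w\ge0$ with $\{w=0\}=\{0\}$. In (II) we have $T_{h_j}\to0$ by \eqref{eq:diam}, so $g\circ T_{h_j}\to1$ locally in a H\"older norm. Hence $\det D^2w=w^q$. The $C^2$ convergence follows from Lemma \ref{lem:smooth} and Theorem \ref{thm:B}(ii).
\end{proof}

\begin{proposition}\label{prop:rigid}
If $w$ is as in Lemma \ref{lem:smooth}, then $w=v_0\circ T$ for some $T\in SL(n)$.
\end{proposition}

\begin{proof}
Theorem \ref{thm:flow} applies to $w$ with $\beta=0$ and $\Gamma\equiv1$. Suppose first that $\cE_w$ is constant. Then $w$ is homogeneous of degree $\ka$, and its level sets are centered ellipsoids by \eqref{eq:soliton} and Theorem \ref{thm:C}. So $w=v_0\circ T$ with $\det T>0$, and the equation gives $\det T=1$. By Lemma \ref{lem:inv}, the constant value of $\cE_w$ is then $\cE_{v_0}$.

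In general, the monotone function $\cE_w$ has limits $\cE_w(\pm\infty)$. The function $w$ satisfies the assumptions of both (I) and (II). Let $w_\infty$ be a limit given by Lemma \ref{lem:compact} with $h_j\to\infty$. By Lemma \ref{lem:inv} and the $C^2$ convergence,
\[
\cE_{w_\infty}(s)=\lim_{j\to\infty}\cE_w(s+\ka^{-1}\log h_j)=\cE_w(+\infty)\qquad\text{for all }s.
\]
By the first paragraph, $\cE_w(+\infty)=\cE_{v_0}$. Taking $h_j\to0$ gives $\cE_w(-\infty)=\cE_{v_0}$ in the same way. Hence $\cE_w$ is constant.
\end{proof}

Thus, in (I) and (II), every sequence of heights has a subsequence along which suitable rescalings of $v$ converge to $v_0$. The maps $T_h$ could still degenerate as $h$ tends to its limit. The next two sections exclude this.

\section{Proof of Theorem \ref{thm:Liouville}}\label{sec:Liouville}

The argument is an improvement of flatness in the spirit of Allard--Almgren \cite{AA81}. It works because every bounded Jacobi field of $v_0$ of order at most $\ka$ comes from a deformation within $\cF$.

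\subsection{Linearized equation}
The linearization of $\log\det D^2v-q\log v$ at $v_0$ is $(\ka v_0)^{-1}\cL$, where
\[
\cL\phi=\frac{r^2\phi_{rr}}{\ka-1}+(n-1)r\phi_r+\Delta_{\bS^{n-1}}\phi-n(\ka-2)\phi .
\]
Here we used $q\ka=n(\ka-2)$. If $Y_l\ne0$ is a spherical harmonic of degree $l$, then $\cL(r^\sigma Y_l)=0$ exactly when
\begin{equation}\label{eq:indicial}
\frac{\sigma(\sigma-1)}{\ka-1}+(n-1)\sigma=l(l+n-2)+n(\ka-2).
\end{equation}
The right-hand side is positive. So there is one negative root and one positive root $\sigma_l$, and $\sigma_l$ increases with $l$. Substitution gives $\sigma_1=\ka-1$ and $\sigma_2=\ka$.

For $l=3$ the right-hand side of \eqref{eq:indicial} is $n\ka+n+3$. The left-hand side equals $n\ka+n+1+\frac2{\ka-1}$ at $\sigma=\ka+1$, and $n\ka+2n+2+\frac6{\ka-1}$ at $\sigma=\ka+2$. Since $\ka>2$, it follows that
\begin{equation}\label{eq:sigma3}
\ka+1<\sigma_3<\ka+2 .
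\end{equation}

\begin{lemma}\label{lem:Jacobi}
Let $\phi$ be a bounded solution of $\cL\phi=0$ in $B_R\setminus\{0\}$, and let $m\ge0$. Then $\phi=\sum_{l\le m}r^{\sigma_l}Y_l+\psi$, where $Y_l$ is a spherical harmonic of degree $l$ and
\[
|\psi|\le C(n,q,m)\,(r/R)^{\sigma_{m+1}}\sup|\phi|\qquad\text{for }r\le R/2 .
\]
\end{lemma}

\begin{proof}
Expand $\phi$ in spherical harmonics. The negative roots of \eqref{eq:indicial} do not occur, because $\phi$ is bounded. Parseval's identity gives the asserted bound for the $L^2(\bS^{n-1})$ norm of $\psi(r\,\cdot)$ for all $r<R$. Since $\cL$ is invariant under dilations, interior estimates on annuli give the pointwise bound.
\end{proof}

\subsection{Decay of the excess}
Define
\[
\mathbf e(h)=h^{-1}\inf_{W\in\cF}\|v-W\|_{L^\infty(S_h)},\qquad \omega(h)=\sup_{S_h}|g-1| .
\]
Under a rescaling \eqref{eq:scale} these functions change only by the corresponding rescaling of the height. By Section \ref{sec:blowup}, $\mathbf e(h)\to0$ in both (I) and (II).

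\begin{proposition}\label{prop:decay}
There is $\theta\in(0,1)$, depending only on $n$ and $q$, with the following property. In situation {\rm(I)} or {\rm(II)}, there is a constant $C$ such that
\[
\mathbf e(\theta h)\le\tfrac12\mathbf e(h)+C\omega(h)
\]
for all $h$ close enough to the limit.
\end{proposition}

\begin{proof}
We fix $\theta$ at the end of the proof. If the claim fails, there are heights $h_j$ tending to the limit with
\[
\e_j:=\mathbf e(\theta h_j)>\tfrac12\mathbf e(h_j)+j\,\omega(h_j).
\]
Then $\e_j\to0$ and $\omega(h_j)/\e_j\to0$. After passing to a subsequence, we have rescalings $v_j$ of $v$ at height $h_j$, with coefficients $g_j$, such that $v_j\to v_0$. Choose $W_j\in\cF$ with $|v_j-W_j|\le2\e_j$ on $\{v_j<1\}$. Let $B_R=\{v_0<1\}$.

The ellipsoids $\{W_j<\frac12\}$ converge to the ball $\{v_0<\frac12\}$. After composing $v_j$ and $W_j$ with unimodular affine maps which tend to the identity, we may therefore assume that $W_j$ is radial. By Theorem \ref{thm:B}, $v_j\to v_0$ and $W_j\to v_0$ in $C^2_{\rm loc}(B_R\setminus\{0\})$.

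The function $\phi_j=(v_j-W_j)/\e_j$ satisfies $|\phi_j|\le2$ and a linear equation
\[
a_j^{ik}\pa_{ik}\phi_j-c_j\phi_j=\e_j^{-1}(g_j-1)v_j^q .
\]
Locally uniformly in $B_R\setminus\{0\}$, the matrix $a_j$ tends to the cofactor matrix of $D^2v_0$, the function $c_j$ tends to $qv_0^{q-1}$, and the right-hand side tends to zero. By interior $W^{2,p}$ estimates, a subsequence of $\phi_j$ converges locally uniformly to a solution of $\cL\phi=0$ with $|\phi|\le2$.

We apply Lemma \ref{lem:Jacobi} with $m=2$. Since $\sigma_1=\ka-1$ and $\sigma_2=\ka$, there are $b\in\R$, $a\in\R^n$ and a symmetric trace-free matrix $M$ with
\[
\phi=b\,r^{\sigma_0}+\langle a+Mx,Dv_0\rangle+\psi,\qquad |\psi|\le C_0(r/R)^{\sigma_3}\quad\text{for }r\le R/2,
\]
where $C_0$ depends only on $n$ and $q$.

Next we realize the first two terms within $\cF$. Put $r_1=R/2$. By Lemma \ref{lem:radial}, there is a radial solution $V_j$ with $V_j=W_j+\e_jb\,r_1^{\sigma_0}$ on $\pa B_{r_1}$. By Lemma \ref{lem:comp}(i), $(V_j-W_j)/\e_j$ is bounded in $B_{r_1}$. So $V_j\to v_0$ in $B_{r_1}$, and by the radial equation $V_j$ and $W_j$ converge to $v_0$ smoothly on compact subsets of $\{r>0\}$. Hence $(V_j-W_j)/\e_j$ solves a linear ordinary differential equation whose coefficients converge locally uniformly on $(0,r_1]$. Every subsequential limit is a bounded radial solution of $\cL\phi=0$ with value $b\,r_1^{\sigma_0}$ at $r_1$. It is therefore equal to $b\,r^{\sigma_0}$.

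Now set
\[
\widetilde W_j(x)=V_j\big(\exp(\e_jM)\,x+\e_ja\big).
\]
Then $\widetilde W_j\in\cF$, and $(v_j-\widetilde W_j)/\e_j\to\psi$ locally uniformly in $B_{r_1}\setminus\{0\}$. Let $r_2=2\theta^{1/\ka}R$, and assume that $\theta$ is so small that $r_2<r_1$. For large $j$ we have $\{v_j<\theta\}\subset B_{r_2}$. Lemma \ref{lem:comp}(ii) in $B_{r_2}$ gives
\[
\e_j\le\theta^{-1}\|v_j-\widetilde W_j\|_{L^\infty(B_{r_2})}\le\theta^{-1}\big(C_02^{\sigma_3}\theta^{\sigma_3/\ka}+o(1)\big)\e_j .
\]
Since $\sigma_3>\ka$, we can fix $\theta$ with $C_02^{\sigma_3}\theta^{\sigma_3/\ka-1}<1$. This gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Liouville}]
In situation (I) we have $\omega\equiv0$. For every large $h$ and every $i\ge1$, Proposition \ref{prop:decay} gives $\mathbf e(h)\le2^{-i}\mathbf e(\theta^{-i}h)$. Letting $i\to\infty$, we obtain $\mathbf e(h)=0$.

So $v$ is a uniform limit on $S_h$ of functions $W_k\in\cF$. For $\min v<t<h$, the sets $\{W_k\le t\}$ converge to $\{v\le t\}$ in the Hausdorff distance. For each $k$ they are concentric homothetic ellipsoids, so the same is true of their limits. Since $h$ is arbitrary, all the sets $\{v\le t\}$ with $t>\min v$ are concentric homothetic ellipsoids. This proves the theorem.
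\end{proof}

\section{Proof of Theorem \ref{thm:zero}}\label{sec:zero}

\subsection{Leading term}

\begin{proof}[Proof of Theorem \ref{thm:zero}(i)]
We are in situation (II). By \eqref{eq:diam}, $\omega(h)\le Ch^c$. Iterating Proposition \ref{prop:decay}, we find $\eta>0$ such that
\[
\mathbf e(h)+\omega(h)<\e:=Ch^\eta\qquad\text{for all small }h.
\]

We first replace the approximating function by an affine image of $v_0$. Choose $W\in\cF$ with $|v-W|\le\e h$ on $S_h$. The ellipsoid $\{W<\frac34h\}$ contains $S_{h/2}$ and is contained in $S_h$. Rescale at height $h$ so that this ellipsoid becomes a ball $B_\rho(0)$. The rescaled function $\tilde v$ satisfies $|\tilde v-\frac34|\le\e$ on $\pa B_\rho$, and it has exactly one zero in $B_\rho$.

Let $\lambda_\pm=(1\mp\e)^{-1/(n-q)}$. By Lemma \ref{lem:comp}(iii), applied to $\lambda_\pm\tilde v$,
\[
\lambda_-(\tfrac34-\e)\le v_0\le\lambda_+(\tfrac34+\e)\qquad\text{on }\pa B_\rho .
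\]
Hence $|\tilde v-v_0|\le C\e$ on $\pa B_\rho$, and the same holds in $B_\rho$ by Lemma \ref{lem:comp}(ii). We scale back and replace $h$ by $2h$. For every small $h$ we obtain $P_h\in SL(n)$ and $a_h\in\R^n$ with
\begin{equation}\label{eq:approx}
\big|v(x)-v_0(P_h(x-a_h))\big|\le Ch^{1+\eta}\qquad\text{on }S_h .
\end{equation}

We now compare the heights $h$ and $h/2$. Put
\[
y=h^{-1/\ka}P_h(x-a_h),\qquad L=P_{h/2}P_h^{-1},\qquad y_0=h^{-1/\ka}P_h(a_{h/2}-a_h).
\]
The set $\{v_0(y)\le\frac14\}$ contains the point $x=0$ and does not meet $\pa S_{h/2}$, so it lies in $S_{h/2}$. On this set, \eqref{eq:approx} gives $|v_0(y)-v_0(L(y-y_0))|\le Ch^\eta$. So the quadratic polynomials $|y|^2$ and $|L(y-y_0)|^2$ differ by at most $Ch^\eta$ on the fixed annulus $\{\frac18\le v_0\le\frac14\}$. Therefore
\[
|L^{\mathsf T}L-I|+|y_0|\le Ch^\eta .
\]
Summing over dyadic heights, we find $T\in SL(n)$ and $a\in\R^n$ such that, along these heights,
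\[
|P_h^{\mathsf T}P_h-T^{\mathsf T}T|\le Ch^\eta,\qquad |a_h-a|\le Ch^{1/\ka+\eta}.
\]
Since $a_h\in S_h$, we have $a=0$. Now \eqref{eq:approx} shows that $B_{ch^{1/\ka}}\subset S_h\subset B_{Ch^{1/\ka}}$, and that
\[
|v-v_0\circ T|\le C|x|^{\ka(1+\eta)} .
\]

Finally, let $g\in C^\gamma$ with $0<\gamma<1$. The functions $\rho^{-\ka}v(\rho x)$ converge to $v_0\circ T$ as $\rho\to0$. By Theorem \ref{thm:B}, they are bounded in $C^{2,\gamma}_{\rm loc}(\R^n\setminus\{0\})$. Their difference with $v_0\circ T$ solves a linear elliptic equation whose right-hand side is locally $O(\rho^\gamma)$ in $C^\gamma$. Schauder estimates on a fixed annulus give \eqref{eq:asymp} with $\delta=\min\{\ka\eta,\gamma\}$. If $g$ is smooth, the higher order Schauder estimates give \eqref{eq:asymp} for all $j$.
\end{proof}

\subsection{Optimal exponent}
Write $\phi=O_\infty(r^\sigma)$ if $|D^j\phi|\le C_jr^{\sigma-j}$ in a punctured neighborhood of the origin for all $j$. For $\sigma>0$, such a function belongs to $C^{[\sigma]}$. By \eqref{eq:asymp}, $v=O_\infty(r^\ka)$ when $g$ is smooth. If $\ka$ is not an even integer, then $v_0$ itself is no better than $C^{[\ka]}$. This proves parts (ii) and (iii) in that case.

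It remains to treat even integers $\ka$. Then $v_0$ is a polynomial and $\ka_*=\sigma_3$. Fix $\gamma\in(0,1)$, and let $C^{k,\gamma}_\sigma(B_\rho)$ be the space of functions on $\overline B_\rho\setminus\{0\}$ with finite norm
\[
\sup_{0<t\le\rho}t^{-\sigma}\|\phi(t\,\cdot)\|_{C^{k,\gamma}(\overline B_1\setminus B_{1/2})}.
\]
In the variable $\log r$, the operator $\cL$ is a translation invariant elliptic operator on a cylinder. So the classical theory of such operators gives the following; see \cite{MP78}.

\begin{thmx}\label{thm:D}
If $\sigma>0$ differs from every $\sigma_l$, then $\cL:C^{2,\gamma}_\sigma(B_\rho)\to C^{0,\gamma}_\sigma(B_\rho)$ has a right inverse $G$ whose norm is bounded independently of $\rho$.
\end{thmx}

For $v=v_0+\phi$, equation \eqref{eq:MA} takes the form
\begin{equation}\label{eq:Q}
\cL\phi=\ka v_0\log g+Q(\phi).
\end{equation}
Here $Q(\phi)$ is $r^\ka$ times a smooth function of $x/r$, $r^{-\ka}\phi$ and $r^{2-\ka}D^2\phi$, which vanishes to second order in the last two arguments. In particular, if $\phi=O_\infty(r^\sigma)$ with $\sigma>\ka$, then $Q(\phi)=O_\infty(r^{2\sigma-\ka})$.

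\begin{proof}[Proof of Theorem \ref{thm:zero}(ii) for even $\ka$]
After a linear change of variables, $T=I$ and $g(0)=1$. Then $\phi=v-v_0=O_\infty(r^{\ka+\delta})$ for some $\delta\in(0,1]$. Since $\ka+1$ is not a root of \eqref{eq:indicial} for $l=1$, there is a multiple $P$ of the polynomial $\langle Dg(0),x\rangle v_0$ with $\cL P=\ka\langle Dg(0),x\rangle v_0$. By \eqref{eq:Q},
\[
\cL(\phi-P)=O_\infty(r^{\ka+2\delta}).
\]
Let $\ka<\sigma\le\ka+2\delta$ with $\sigma<\sigma_4$ and $\sigma\ne\sigma_3$. By Theorem \ref{thm:D} and Schauder estimates, $\phi-P$ is the sum of a function in $O_\infty(r^\sigma)$ and a solution of the homogeneous equation which is $o(r^\ka)$. By Lemma \ref{lem:Jacobi},
\[
\phi=P+r^{\sigma_3}Y_3+O_\infty(r^\sigma).
\]
Since $\sigma_3>\ka+1$, this allows us to replace $\delta$ by $\min\{2\delta,1\}$. After finitely many steps, $\delta=1$. By \eqref{eq:sigma3} we can then take $\sigma>\sigma_3$. Thus $v=v_0+P+O_\infty(r^{\sigma_3})$, and so $v\in C^{[\sigma_3]}$.
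\end{proof}

The sharp example is obtained by a contraction around the model solution, as in \cite[Section 6]{CKL} and \cite{CHS84}.

\begin{proof}[Proof of Theorem \ref{thm:zero}(iii) for even $\ka$]
Let $g\equiv1$ and $\phi_0=r^{\sigma_3}Y_3$ with $Y_3\ne0$. Fix $\sigma$ with $\sigma_3<\sigma<\min\{\sigma_4,2\sigma_3-\ka\}$. On the closed unit ball of $C^{2,\gamma}_\sigma(B_\rho)$, consider the map $\psi\mapsto G\,Q(\phi_0+\psi)$. Its values have norm at most $C\rho^{2\sigma_3-\ka-\sigma}$, and its Lipschitz constant is at most $C\rho^{\sigma_3-\ka}$. So it has a fixed point $\psi$ when $\rho$ is small.

For small $\rho$, the function $v=v_0+\phi_0+\psi$ belongs to $C^2(B_\rho)$, and $v>0$ and $D^2v>0$ away from the origin. By \eqref{eq:Q}, it solves $\det D^2v=v^q$. Finally, $v-v_0=r^{\sigma_3}Y_3+O(r^\sigma)$, where $v_0$ is a polynomial and $\sigma_3$ is not an integer by \eqref{eq:sigma3}. Hence $v\notin C^{[\sigma']}$ for every $\sigma'>\sigma_3$.
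\end{proof}

\section{Proof of Theorem \ref{thm:trans}}\label{sec:trans}

Equation \eqref{eq:trans} is \eqref{eq:gen} with
\[
q=0,\qquad \beta=\tfrac1\alpha-n-2>0,\qquad \Gamma=(1+|Dv|^{-2})^{-\beta/2}.
\]
Here $N=\frac1\alpha-2$, so $\frac1{N+1}=\frac\alpha{1-\alpha}$, and $\ka$ is the exponent in the theorem. The entropy is no longer affine invariant, and this is what bounds the eccentricity of the level sets.

\subsection{Uniform estimates}

\begin{lemma}\label{lem:growth}
There is $c>0$ such that $v(x)\ge c|x|^{1+c}-C$ in $\R^n$.
\end{lemma}

\begin{proof}
Let $w$ be the Legendre transform of $v$. The open set $U=Dv(\R^n)$ is the interior of $\{w<\infty\}$, and $\det D^2w=(1+|y|^2)^{\beta/2}$ in $U$.

We claim that $w=\infty$ on $\pa U$. Suppose that $w(y_0)<\infty$ at some $y_0\in\pa U$, and let $e$ be an outer normal of $U$ there. Then $v-\langle y_0,x\rangle$ is bounded below and nonincreasing in the direction $e$. As in Lemma \ref{lem:smooth}, $Dv$ is bounded on $Z=B_1+\R_+e$, so $\mu_v(Z)<\infty$. But \eqref{eq:trans} then gives $\det D^2v\ge c>0$ on $Z$, a contradiction.

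The function $w$ is lower semicontinuous and superlinear, and it attains its minimum at $y_1=Dv(0)$. By the claim, the sets $Z_t=\{w<w(y_1)+t\}$ are compactly contained in $U$. Normalize $Z_t$ by an affine map, so that $B_1\subset Z_t\subset B_n$. The Monge--Amp\`ere density of the transformed function is a fixed power of a nonnegative quadratic polynomial. By compactness in the space of such polynomials, its integral over $B_n$ is at most $C$ times its integral over $B_{1/2}$. The latter integral is at most $Ct^n$, because $|Dw|\le2t$ in $B_{1/2}$.

By Theorem \ref{thm:A}, $Z_{t/2}$ has distance at least $c$ from $\pa Z_t$ in these coordinates. Hence $(1+c)(Z_{t/2}-y_1)\subset Z_t-y_1$ for all $t>0$. It follows that $U=\R^n$ and $w(y)\le C(1+|y|)^{M}$ for some $M>1$. Taking Legendre transforms gives the lemma.
\end{proof}

After a translation and the addition of a constant, which do not affect the conclusion of the theorem, we may assume $v(0)=\min v=0$. Then Theorem \ref{thm:flow} applies.

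\begin{lemma}\label{lem:bounds}
For large $s$, the function $H$ and all its derivatives are uniformly bounded, and $H$, $A$ and the principal radii of $\pa\Omega_s$ are bounded below by a positive constant.
\end{lemma}

\begin{proof}
By convexity, $|Dv(x)|\ge v(x)/|x|$. So Lemma \ref{lem:growth} gives $|1-\Gamma|\le Ce^{-cs}$. The support function $u$ of $\{v\le t\}$ is concave in $t$ and vanishes at $t=0$. Hence $tu_t\le u$, that is, $A\le\ka H$. It follows that $|\pa_sH|\le\ka H$. Since $\int H/K=n|\Omega_s|$, formula \eqref{eq:mono} gives $\cE_v'\le Ce^{-cs}\cE_v$. Thus $\cE_v$ is bounded as $s\to\infty$, and
\[
|\Omega_s|\le C,\qquad N\int_{\Omega_s^\circ}|y|^\beta\,dy=\int_{\bS^{n-1}}H^{-N}\le C,
\]
where $\Omega_s^\circ$ is the polar body.

By the elementary lower bound $|\Omega_s||\Omega_s^\circ|\ge c_n$, we have $|\Omega_s^\circ|\ge c$. Choose $y_*\in\Omega_s^\circ$ with $|y_*|=1/\min H$. The set $\frac34y_*+\frac14\Omega_s^\circ$ lies in $\Omega_s^\circ$, and $|y|\ge|y_*|/2$ on it. Since $\beta>0$, we conclude that $|y_*|\le C$. So $H\ge c$, and then the volume bound gives $H\le C$.

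Consequently $v_\lambda(x)=\lambda^{-\ka}v(\lambda x)$ is comparable to $|x|^\ka$ for $|x|\ge C/\lambda$, and $|Dv_\lambda|$ is comparable to $|x|^{\ka-1}$ there. Moreover
\[
\det D^2v_\lambda=(\lambda^{2-2\ka}+|Dv_\lambda|^2)^{-\beta/2}.
\]
Every subsequential limit of $v_\lambda$ is superlinear, so its contact sets with supporting planes are compact. It is therefore strictly convex, by Theorem \ref{thm:B}(i). Theorem \ref{thm:B}(ii) gives local $C^{1,\gamma_0}$ bounds for $v_\lambda$ away from the origin, and then local $C^{2,\gamma_0}$ bounds. Schauder theory bounds all higher derivatives, and the equation bounds $D^2v_\lambda$ from below. These are the asserted estimates.
\end{proof}

\subsection{Uniqueness of the limit}
We follow the method of Simon \cite{Sim83}, which was applied to first order Gauss curvature flows by Andrews \cite{And97}. For a convex body $\Omega$ with support function $H>0$ and Gauss curvature $K>0$, let
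\[
J(H)=\ka^{-N}|\Omega|+\frac{\ka-1}N\int_{\bS^{n-1}}H^{-N},\qquad \cM(H)=\frac{\ka^{-N}}K-(\ka-1)H^{-N-1}.
\]
Then $\cM$ is the $L^2$ gradient of $J$, and its zeros are the solutions of \eqref{eq:soliton}. Since $1/K=\det(\nabla^2H+HI)$, it is a real analytic map from an open subset of $C^{2,\gamma}(\bS^{n-1})$ to $C^\gamma(\bS^{n-1})$. Its derivative is elliptic and self-adjoint, hence Fredholm of index zero. These are the hypotheses of the \L ojasiewicz--Simon inequality in the form of \cite{FM20}, which reads as follows.

\begin{thmx}[\cite{Sim83,FM20}]\label{thm:E}
If $\cM(H_0)=0$, then there are $\vartheta\in(0,\frac12]$ and $C$ such that $|J(H)-J(H_0)|^{1-\vartheta}\le C\|\cM(H)\|_{C^\gamma}$ for all $H$ in a $C^{2,\gamma}$ neighborhood of $H_0$.
\end{thmx}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
Put $\tau=2(\ka-1)$. We have $\Gamma=(1+\ka^{-2}e^{-\tau s}A^2)^{-\beta/2}$, so $1-\Gamma$ and all its derivatives are $O(e^{-\tau s})$ by Lemma \ref{lem:bounds}. By \eqref{eq:mono}, the limit $\cE_v(\infty)$ exists. If $C_1$ is large, then $F(s)=\cE_v(s)-\cE_v(\infty)+C_1e^{-\tau s}$ decreases to zero, and $-F'$ is comparable to $\|\pa_sH\|_{L^2}^2+e^{-\tau s}$. For large integers $i$, define $d_i>0$ by
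\[
d_i^2=F(i-1)-F(i+2).
\]
Then $d_i\to0$ and $e^{-\tau i}\le Cd_i^2$.

Differentiating \eqref{eq:flow} in $s$, we see that $\pa_sH$ solves a uniformly elliptic linear equation on $\bS^{n-1}\times(i-1,i+2)$. Its coefficients are bounded with all derivatives, and its right-hand side is $O(e^{-\tau i})$ with all derivatives. Interior estimates give
\begin{equation}\label{eq:di}
\|\pa_sH\|_{C^{2,\gamma}(\bS^{n-1}\times[i,i+1])}\le Cd_i .
\end{equation}
By \eqref{eq:flow}, and since $\Psi$ vanishes to second order at $A=H$, it follows that
\[
\|\cM(H(\cdot,i))\|_{C^\gamma}\le Cd_i,\qquad |\cE_v(i)-J(H(\cdot,i))|\le Cd_i^2 .
\]
So the subsequential limits of $H(\cdot,i)$ in $C^{2,\gamma}$ form a compact set of zeros of $\cM$ on which $J=\cE_v(\infty)$. We cover this set by finitely many of the neighborhoods in Theorem \ref{thm:E}. This gives $\vartheta\in(0,\frac12]$ with $F(i)^{1-\vartheta}\le Cd_i$ for all large $i$. Since $F(i-1)\le F(i)+d_i^2$, also $F(i-1)^{1-\vartheta}\le Cd_i$. By concavity,
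\[
F(i-1)^\vartheta-F(i+2)^\vartheta\ge\vartheta F(i-1)^{\vartheta-1}d_i^2\ge c\,d_i .
\]
Hence $\sum d_i<\infty$. By \eqref{eq:di}, $H(\cdot,s)$ converges uniformly as $s\to\infty$. By Lemma \ref{lem:bounds} the convergence is smooth, and the limit solves \eqref{eq:soliton}. Thus the sublevel sets of $v_\lambda$ converge to the dilates of a shrinker, and the estimates in the proof of Lemma \ref{lem:bounds} give the smooth convergence of $v_\lambda$ away from the origin.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA81} W. K. Allard and F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).

\bibitem{And96} B. Andrews, \emph{Contraction of convex hypersurfaces by their affine normal}, J. Differential Geom. 43 (1996).

\bibitem{And97} B. Andrews, \emph{Monotone quantities and unique limits for evolving convex hypersurfaces}, Int. Math. Res. Not. (1997).

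\bibitem{Caf90a} L. A. Caffarelli, \emph{A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity}, Ann. of Math. 131 (1990).

\bibitem{Caf90b} L. A. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990).

\bibitem{Caf91} L. A. Caffarelli, \emph{Some regularity properties of solutions of Monge Amp\`ere equation}, Comm. Pure Appl. Math. 44 (1991).

\bibitem{CHS84} L. Caffarelli, R. Hardt and L. Simon, \emph{Minimal surfaces with isolated singularities}, Manuscripta Math. 48 (1984).

\bibitem{CL03} L. Caffarelli and Y. Y. Li, \emph{An extension to a theorem of J\"orgens, Calabi, and Pogorelov}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{Cal58} E. Calabi, \emph{Improper affine hyperspheres of convex type and a generalization of a theorem by K. J\"orgens}, Michigan Math. J. 5 (1958).

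\bibitem{Cal72} E. Calabi, \emph{Complete affine hyperspheres I}, Symposia Mathematica X (1972).

\bibitem{CCK} B. Choi, K. Choi and S. Kim, \emph{Translating surfaces under flows by sub-affine-critical powers of Gauss curvature}, preprint, 2021.

\bibitem{CKL} K. Choi, M. Kim and T. Lee, \emph{Curvature bound for $L_p$ Minkowski problem}, arXiv:2304.11617.

\bibitem{CW06} K.-S. Chou and X.-J. Wang, \emph{The $L_p$-Minkowski problem and the Minkowski problem in centroaffine geometry}, Adv. Math. 205 (2006).

\bibitem{CT25} T. C. Collins and F. Tong, \emph{Boundary regularity of optimal transport maps on convex domains}, preprint, 2025.

\bibitem{DS09} P. Daskalopoulos and O. Savin, \emph{On Monge--Amp\`ere equations with homogeneous right-hand sides}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{FM20} P. Feehan and M. Maridakis, \emph{\L ojasiewicz--Simon gradient inequalities for analytic and Morse--Bott functions on Banach spaces}, J. Reine Angew. Math. 765 (2020).

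\bibitem{Fig17} A. Figalli, \emph{The Monge--Amp\`ere equation and its applications}, European Mathematical Society, 2017.

\bibitem{HTW24} G. Huang, L. Tang and X.-J. Wang, \emph{Regularity of free boundary for the Monge--Amp\`ere obstacle problem}, Duke Math. J. 173 (2024).

\bibitem{JW14} H. Jian and X.-J. Wang, \emph{Existence of entire solutions to the Monge--Amp\`ere equation}, Amer. J. Math. 136 (2014).

\bibitem{JTX25} T. Jin, X. Tu and J. Xiong, \emph{Regularity and classification of the free boundary for a Monge--Amp\`ere obstacle problem}, arXiv:2504.21253.

\bibitem{JX16} T. Jin and J. Xiong, \emph{Solutions of some Monge--Amp\`ere equations with isolated and line singularities}, Adv. Math. 289 (2016).

\bibitem{Jor54} K. J\"orgens, \emph{\"Uber die L\"osungen der Differentialgleichung $rt-s^2=1$}, Math. Ann. 127 (1954).

\bibitem{LL26} Y. Liu and J. Lu, \emph{Remarks on uniqueness and nonuniqueness for the isotropic $L_p$-Minkowski problem with $p<-n$}, arXiv:2611.22527.

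\bibitem{Lut93} E. Lutwak, \emph{The Brunn--Minkowski--Firey theory I. Mixed volumes and the Minkowski problem}, J. Differential Geom. 38 (1993).

\bibitem{MP78} V. G. Maz'ya and B. A. Plamenevskii, \emph{Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary}, Math. Nachr. 81 (1978).

\bibitem{Pet85} C. M. Petty, \emph{Affine isoperimetric problems}, Ann. New York Acad. Sci. 440 (1985).

\bibitem{Pog72} A. V. Pogorelov, \emph{On the improper convex affine hyperspheres}, Geom. Dedicata 1 (1972).

\bibitem{Raj26} D. Rajpal, \emph{Uniqueness of $L_p$ Minkowski problem in the supercritical range near the affine exponent}, arXiv:2611.27558.

\bibitem{Sav05} O. Savin, \emph{The obstacle problem for Monge Ampere equation}, Calc. Var. Partial Differential Equations 22 (2005).

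\bibitem{Sim83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem{Urb98} J. Urbas, \emph{Complete noncompact self-similar solutions of Gauss curvature flows I. Positive powers}, Math. Ann. 311 (1998).

\bibitem{Wei99} G. S. Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999).

\end{thebibliography}

\end{document}
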